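\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}

\newcommand{\G}{\mathsf{G}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\ggo}{\mathfrak{g}}
\newcommand{\ngo}{\mathfrak{n}}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\hg}{\mathfrak{h}}
\newcommand{\kg}{\mathfrak{k}}
\newcommand{\sug}{\mathfrak{su}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\unm}{\tfrac12}
\newcommand{\ddt}{\tfrac{d}{dt}}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
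\newtheorem{teointro}{Theorem}
\renewcommand{\theteointro}{\Alph{teointro}}
\newtheorem{corointro}[teointro]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Pluriclosed flow on Lie groups]{Global existence and convergence of the pluriclosed flow on Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every Lie group the pluriclosed flow of left-invariant metrics exists for all positive times and that, suitably normalized, it subconverges to solitons. On every solvable Lie group, and more generally whenever the Lie algebra does not contain $\sug(2)$, no subsequence is needed: the blow-down converges to a single expanding soliton, which depends only on the invariant Aeppli class of the initial metric. The proofs rest on a contraction property of the flow and on semialgebraic geometry.
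\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A Hermitian metric $g$ on a complex manifold $(M^{2n},J)$ is \emph{pluriclosed}, or \emph{SKT}, if its fundamental form $\omega=g(J\cdot,\cdot)$ satisfies $\partial\bar\partial\omega=0$. Streets and Tian \cite{ST10} extended the K\"ahler-Ricci flow to these metrics by means of the \emph{pluriclosed flow}
\begin{equation}\label{eqn_flow}
 \frac{\partial}{\partial t}\omega=-(\rho^B)^{1,1},\qquad \omega(0)=\omega_0,
\end{equation}
where $\rho^B$ is the Ricci form of the Bismut connection. This article is about left-invariant solutions on a connected Lie group $\G$ with Lie algebra $\ggo$ and left-invariant complex structure $J$.

Arroyo and Lafuente \cite{AL19} showed that on $2$-step nilpotent and on almost-abelian groups, normalized solutions converge to solitons. Related results cover complex surfaces \cite{Bol16}, some almost-nilpotent groups \cite{FP22} and Oeljeklaus-Toma manifolds \cite{FuV24}. The most general results that we know of are due to Fusi, Lafuente and Stanfield. They proved long-time existence on groups diffeomorphic to Euclidean space \cite{FLS24}. More recently they proved that if the Killing form is positive semi-definite, as it is for completely solvable groups, then every sequence of blow-downs has a subsequence converging to an expanding soliton \cite[Thm.~C]{FLS26}. For compact groups see \cite{Lau26}, and for quotients carrying suitable balanced metrics see \cite{FV26}.

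Our first main result settles the existence problem with no assumption on the group.

\begin{teointro}\label{thm_A}
On any Lie group $(\G,J)$, the pluriclosed flow starting at a left-invariant pluriclosed metric exists for all positive times. Its curvature and torsion remain bounded.
\end{teointro}

On a compact quotient $\Gamma\backslash\G$ the first Chern class vanishes in Aeppli cohomology. Thus Theorem \ref{thm_A} confirms the maximal existence conjecture \cite[Conj.~5.2]{ST13} for invariant initial data on all such quotients.

The long-time behavior is governed by the generalized scalar curvature $S:=\scal-\tfrac1{12}|c|^2$, where $c$ is the torsion $3$-form of the Bismut connection. It is non-decreasing along the flow, and we will see that it has a finite limit $S_\infty\geq0$. The flow preserves the \emph{invariant Aeppli class} $[\omega_0]:=\{\omega_0+(d\alpha)^{1,1}:\alpha\in\ggo^*\}$.

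\begin{teointro}\label{thm_B}
Let $g(t)$ be a left-invariant pluriclosed flow solution on any Lie group $(\G,J)$.
\begin{enumerate}[(i)]
\item If $S_\infty=0$, then as $t\to\infty$ the metrics $t^{-1}g(t)$ converge in the local Cheeger-Gromov sense to a locally homogeneous expanding pluriclosed soliton. Any other solution $g'(t)$ with $S_\infty=0$ in the same invariant Aeppli class satisfies $g'(t)=(1+O(t^{-1/4}))\,g(t)$ and has the same limit.
\item If $S_\infty>0$, then every sequence $t_j\to\infty$ has a subsequence along which $g(t_j)$ converges in the local Cheeger-Gromov sense to a non-flat, locally homogeneous, Bismut-Ricci flat fixed point of the flow.
\end{enumerate}
If $\ggo$ contains no subalgebra isomorphic to $\sug(2)$, then every solution is as in (i).
\end{teointro}

The notions of convergence are recalled in Section \ref{sec_conv}. In (i) the whole family converges, not just a subsequence. Bi-invariant metrics on $\mathsf{SU}(2)\times\RR$ show that (ii) does occur. On solvable groups the convergence is global.

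\begin{teointro}\label{thm_C}
Let $g(t)$ be a left-invariant pluriclosed flow solution on a simply-connected solvable Lie group $(\G,J)$. As $t\to\infty$, the metrics $t^{-1}g(t)$ converge in the pointed Cheeger-Gromov sense to a left-invariant expanding pluriclosed soliton $(\bar\G,\bar J,\bar g)$ on a simply-connected solvable Lie group. Up to holomorphic isometry, the limit depends only on $[\omega_0]$. If $[\omega_0]$ contains a flat K\"ahler metric, then $g(t)$ itself converges to it. Otherwise $(\rho^B)^{1,1}(\bar g)\neq0$.
\end{teointro}

Compared with \cite[Thm.~C]{FLS26}, the hypothesis on the Killing form is removed and the limit is shown to be unique. The dependence on $[\omega_0]$ cannot be dropped, see Example \ref{ex_class}. We also obtain the growth of the metric without any change of coordinates.

\begin{corointro}\label{cor_D}
If $S_\infty=0$, then for each non-zero $X\in\ggo$ there is a rational number $p\in[0,1]$ such that $t^{-p}g(t)(X,X)$ has a finite positive limit. In particular, $t^{-1}\omega(t)$ converges in $\Lambda^2\ggo^*$.
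\end{corointro}

Two questions are left open. We do not prove that the limit in Theorem \ref{thm_B} (ii) is independent of the subsequence, nor that (ii) always occurs when $\ggo$ contains $\sug(2)$.

Let us describe the proofs. The papers \cite{AL19,FLS26} use the bracket flow and moment maps, as do B\"ohm and Lafuente \cite{BL18} in their proof that immortal homogeneous Ricci flows subconverge to expanding solitons. We keep the bracket fixed instead, and write $\omega(t)=\omega_0+(d\alpha(t))^{1,1}$. This is the invariant form of the one-form reduction of the flow \cite{ST10,Str16}. The convex set of admissible potentials $\alpha$ carries a natural Riemannian metric, and our main observation is that \emph{the flow does not increase distances in this metric}. The underlying Bochner identity, which gives Theorem \ref{thm_A}, is related in spirit to Streets' maximum principle for the one-form potential on K\"ahler backgrounds \cite{Str26}. The first variation of the volume on an invariant Aeppli class, which we use repeatedly, also plays a central role in \cite{Kwo26}.

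When $S_\infty=0$, the contraction property implies that $g(t)$ is determined, up to a small relative error, by a number of approximate time steps which does not depend on $t$. Hence the solution stays close to a semialgebraic curve. Bounded semialgebraic functions have limits, so all scale-invariant geometric quantities converge. This gives uniqueness and self-similarity of the limit at once.

Section \ref{sec_prelim} fixes the notation and the background material. The contraction property and long-time existence are proved in Section \ref{sec_exist}. Section \ref{sec_curv} contains the curvature bounds and the steady case, Section \ref{sec_exp} the expanding case, and Section \ref{sec_solv} the proof of Theorem \ref{thm_C}. A derivative estimate is deferred to Appendix \ref{app}.

\section{Preliminaries}\label{sec_prelim}

All tensors on $\G$ are left-invariant and are identified with tensors on $\ggo$, where $\dim\ggo=2n$. We write $\{e_k,Je_k\}_{k=1}^n$, or $\{E_i\}_{i=1}^{2n}$, for a $g$-orthonormal basis. We use full tensor norms, so that $\la A,B\ra=\tr AB^t$ for endomorphisms. For a $2$-form $\psi$ we set $\tr_\omega\psi:=\sum_k\psi(e_k,Je_k)$.

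\subsection{SKT metrics on Lie groups}

Let $\nabla$ be the Levi-Civita connection of a Hermitian metric $g$, and put
\[
 c:=d\omega(J\cdot,J\cdot,J\cdot),\qquad g(\nabla^\pm_XY,Z):=g(\nabla_XY,Z)\pm\unm c(X,Y,Z).
\]
Both connections are metric. The Bismut connection is $\nabla^+$; it satisfies $\nabla^+J=0$, and $\rho^B(X,Y)=-\sum_kg(R^+(X,Y)e_k,Je_k)$ with $R^\pm(X,Y)=[\nabla^\pm_X,\nabla^\pm_Y]-\nabla^\pm_{[X,Y]}$. The metric is SKT if and only if $dc=0$, and in that case \cite{Bis89}
\begin{equation}\label{eqn_bismut}
 g(R^+(X,Y)Z,W)=g(R^-(Z,W)X,Y).
\end{equation}
We define a vector $V$ and two $1$-forms $U,\chi$ by
\[
 V:=\sum_k[Je_k,e_k],\qquad U(X):=\tr\ad X,\qquad \chi(X):=\unm\tr(J\ad X)+\unm U(JX).
\]
Only $V$ depends on the metric. Since $da(X,Y)=-a([X,Y])$, we have
\begin{equation}\label{eqn_trace}
 \tr_\omega da=a(V),\qquad a\in\ggo^*.
\end{equation}
The next formula is essentially that of \cite{Vez13}. We include the proof because the signs matter.

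\begin{lemma}\label{lem_rho}
We have $\rho^B=-d\vt$, where $\vt:=V^\flat-\chi$. Moreover, $dU=0$, $d\chi$ is of type $(1,1)$, and
\begin{equation}\label{eqn_V}
 V^\flat(X)=\tr_\omega(\iota_Xc)+U(JX).
\end{equation}
\end{lemma}

\begin{proof}
Explicitly, $c(X,Y,Z)=-g([JX,JY],Z)-g([JY,JZ],X)-g([JZ,JX],Y)$, which gives \eqref{eqn_V}. By Koszul's formula, $\sum_kg(\nabla_Xe_k,Je_k)=\unm g(V,X)-\unm\tr(J\ad X)$. Therefore
\[
 -\unm\tr(J\nabla^+_X)=\sum_kg(\nabla^+_Xe_k,Je_k)=\vt(X).
\]
The endomorphisms $\nabla^+_X$ commute with $J$, so $\tr(J[\nabla^+_X,\nabla^+_Y])=0$ and $\rho^B(X,Y)=\vt([X,Y])$. Clearly $U$ vanishes on commutators. Finally, for $Z$ in the subalgebra $\ggo^{1,0}$ we have $\tr(\ad Z|_{\ggo^{1,0}})=-\sqrt{-1}\,\chi(Z)$, so $\chi$ vanishes on $[\ggo^{1,0},\ggo^{1,0}]$.
\end{proof}

\begin{remark}
In the almost-abelian notation of \cite{AL19}, Lemma \ref{lem_rho} gives $\rho^B(e_1,e_{2n})=-(a^2-\unm a\tr A+|v|^2)$. In the December 2017 preprint version of \cite{AL19} the middle term has the opposite sign. This accounts for the solutions with finite extinction time stated there, which are also excluded by \cite{FLS24}.
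\end{remark}

\subsection{The flow of potentials}

Fix an SKT metric $\omega_0$ and consider the open convex set
\[
 \Omega:=\{\alpha\in\ggo^*:\ \omega_\alpha:=\omega_0+(d\alpha)^{1,1}>0\}.
\]
Each $\omega_\alpha$ is SKT. We denote the associated objects by $g_\alpha$, $c_\alpha$, $V_\alpha$, $\vt(\alpha)$ and $|\cdot|_\alpha$. Notice that $g_\alpha$ and $c_\alpha$ are affine functions of $\alpha$. By Lemma \ref{lem_rho}, the left-invariant solutions of \eqref{eqn_flow} in $[\omega_0]$ are the curves $\omega_{\alpha(t)}$ with
\begin{equation}\label{eqn_ode}
 \dot\alpha=\vt(\alpha).
\end{equation}
We make $\Omega$ a Riemannian manifold by assigning the length $|a|_\alpha$ to the vector $a\in T_\alpha\Omega=\ggo^*$. The resulting distance is denoted by $\dist$.

\subsection{Convergence and solitons}\label{sec_conv}

Set $T_0:=c$ and $T_k:=(\nabla^{k-1}\Rm,\nabla^kc)$ for $k\geq1$. Since $\nabla^+J=0$, these tensors and $J$ determine all covariant derivatives of $J$. A \emph{scalar invariant} $P(g)$ is the value of a $\U(n)$-invariant polynomial on the components of finitely many $T_k$ in a unitary frame.

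A sequence, or a one-parameter family, of left-invariant Hermitian metrics $g_j$ converges in the \emph{local Cheeger-Gromov sense} if there are $r>0$ and $g_j$-unitary frames $u_j:\CC^n\to T_e\G$ such that the pull-backs of $(J,g_j)$ by $\exp^{g_j}_e\circ u_j$ converge smoothly to a Hermitian structure on the ball $B_r\subset\CC^n$. It converges in the \emph{pointed Cheeger-Gromov sense} to a complete $(M,\bar J,\bar g,o)$ if the pull-backs of $(J,g_j)$ converge smoothly to $(\bar J,\bar g)$ under open embeddings, sending $o$ to $e$, of sets which exhaust $M$. We use two standard facts.

\begin{enumerate}[(F1)]
\item If for each $k$ the sequence $|T_k(g_j)|$ is bounded, then a subsequence converges locally \cite{Ham95}. All scalar invariants of the limit are constant functions.
\item A Hermitian manifold whose scalar invariants are constant is locally homogeneous, hence real analytic. If two such manifolds have the same scalar invariants, then there is a unitary map between their tangent spaces matching all the $T_k$. Any such map defines, through the exponential maps, a local holomorphic isometry. This is the Hermitian version of Singer's theorem \cite{Sin60,Sek78,CN99}.
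\end{enumerate}

A metric $\bar g$ is an \emph{expanding pluriclosed soliton} if $s\,\varphi_s^*\bar g$ solves the flow for a smooth family of biholomorphisms $\varphi_s$, $s>0$, with $\varphi_1=\mathrm{id}$. For locally homogeneous metrics, the $\varphi_s$ are understood as germs at a base point.

\section{Contraction and long-time existence}\label{sec_exist}

\subsection{A Bochner identity}

\begin{lemma}\label{lem_bochner}
Let $g$ be SKT, let $Y\in\ggo$ and $a=Y^\flat$, and define a symmetric endomorphism $h$ by $g(hE,F)=(da)^{1,1}(E,JF)$. Then
\begin{equation}\label{eqn_bochner}
 \rho^B(Y,JY)=-|\nabla^-Y|^2+|h|^2-2g(hV,Y).
\end{equation}
If $da$ is of type $(1,1)$, then $\rho^B(Y,JY)=-|\nabla^+Y|^2$.
\end{lemma}

\begin{proof}
For $X\in\ggo$ define endomorphisms by $M_XE:=\nabla^-_EX$, $N_XE:=\nabla^+_EX$ and $g(A_XE,F):=dX^\flat(E,F)$. The identity $\nabla^+_XE-\nabla^-_EX=[X,E]$ has two consequences:
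\begin{equation}\label{eqn_M}
 M_X+\ad X\ \text{ is skew-symmetric},\qquad M_X=N_X^t+A_X.
\end{equation}
By \eqref{eqn_bismut}, $\rho^B(Y,JY)=-\sum_kg(R^-(e_k,Je_k)Y,JY)$. As $\nabla^-$ is metric, this reads
\begin{equation}\label{eqn_rhoM}
 \rho^B(Y,JY)=\la M_YJ,M_{JY}\ra-g(M_YV,JY).
\end{equation}

Put $K:=M_{JY}+M_YJ$. Since $N_{JY}=JN_Y$, we get $K=A_{JY}+A_YJ$ from \eqref{eqn_M}. That is,
\begin{equation}\label{eqn_K}
 g(KE,F)=g\big(Y,J[E,F]-[JE,F]\big).
\end{equation}
Integrability of $J$ says that $J\ad E-\ad JE$ commutes with $J$, and it implies that \eqref{eqn_K} is unchanged when $(E,F)$ is replaced by $(JE,JF)$. So $K$ commutes with $J$. Splitting into parts that commute and anticommute with $J$, we may therefore write
\[
 A_Y=hJ+B,\qquad A_{JY}=\kappa-BJ,\qquad K=\kappa-h,
\]
where $BJ=-JB$, and $\kappa$ is skew-symmetric and commutes with $J$. Both $h$ and $\kappa J$ are symmetric, so \eqref{eqn_M} yields
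\begin{equation}\label{eqn_pair}
\begin{aligned}
 \la M_YJ,h\ra&=\la K-M_{JY},h\ra=-|h|^2+\la\ad JY,h\ra,\\
 \la M_YJ,\kappa\ra&=-\la M_Y,\kappa J\ra=\la\ad Y,\kappa J\ra.
\end{aligned}
\end{equation}

The Jacobi identity gives $[X,V]=-\sum_i[[X,E_i],JE_i]$, and thus
\begin{equation}\label{eqn_jacobi}
 g([X,V],Z)=-\la\ad X,A_ZJ\ra,\qquad X,Z\in\ggo.
\end{equation}
From \eqref{eqn_K} and \eqref{eqn_jacobi} we obtain
\begin{align*}
 g(KY,V)&=\la\ad Y,A_{JY}J\ra+\la\ad JY,A_YJ\ra\\
 &=\la\ad Y,\kappa J\ra-\la\ad JY,h\ra+\la J\ad Y-\ad JY,JB\ra.
\end{align*}
The last term vanishes, because its first entry commutes with $J$ and its second anticommutes with $J$. Comparing with \eqref{eqn_pair}, we find $\la M_YJ,K\ra=|h|^2+g(KY,V)$. Moreover $g(M_YV,JY)=-g(M_{JY}V,Y)=-g(KV,Y)$, since the image of $M_Y$ is orthogonal to $Y$. Substituting $M_{JY}=K-M_YJ$ in \eqref{eqn_rhoM} now gives
\[
 \rho^B(Y,JY)=-|M_Y|^2+|h|^2+g(KY,V)+g(KV,Y),
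\]
which is \eqref{eqn_bochner}.

If $da$ is of type $(1,1)$, then $B=0$, and \eqref{eqn_jacobi} gives $\la\ad JY,h\ra=g([JY,V],Y)=g(hV,Y)$. By \eqref{eqn_M} and \eqref{eqn_pair},
\[
 |N_Y|^2=|M_YJ+h|^2=|M_Y|^2-|h|^2+2g(hV,Y),
\]
and the second claim follows from the first.
\end{proof}

\subsection{The contraction property}

\begin{proposition}\label{prop_mono}
Let $\alpha(t)$ solve \eqref{eqn_ode}, and take all norms with respect to $g_{\alpha(t)}$.
\begin{enumerate}[(i)]
\item If $a(t)$ solves the linearization of \eqref{eqn_ode} along $\alpha(t)$, then $\ddt|a|^2=-|\nabla^-a|^2$. This applies in particular to $a=\vt(\alpha(t))$.
\item If $a$ is constant and $da$ is of type $(1,1)$, then $\ddt|a|^2=-|\nabla^+a|^2$. This applies in particular to $\chi$ and $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $a=Y^\flat$ at the given time. The change of the metric contributes $-\dot g(Y,Y)=\rho^B(Y,JY)$ to $\ddt|a|^2$, so (ii) follows from Lemma \ref{lem_bochner}.

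For (i), let $\delta$ denote differentiation on $\Omega$ in the direction $a$. Then $\delta g=g(h\cdot,\cdot)$ with $h$ as in Lemma \ref{lem_bochner}, and $\dot a=\delta\vt=(hV+\delta V)^\flat$. Differentiating \eqref{eqn_trace} with $a$ fixed gives $a(\delta V)=-\unm|h|^2$. Hence
\[
 \ddt|a|^2=\rho^B(Y,JY)+2g(hV,Y)-|h|^2=-|\nabla^-Y|^2.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm_contr}
Equation \eqref{eqn_ode} defines maps $\Phi_t:\Omega\to\Omega$ for all $t\geq0$, and they are $1$-Lipschitz. For every piecewise $C^1$ curve $\gamma:[s_0,s_1]\to\Omega$,
\begin{equation}\label{eqn_defect}
 \dist\big(\gamma(s_1),\Phi_{s_1-s_0}(\gamma(s_0))\big)\leq\int_{s_0}^{s_1}\big|\gamma'(s)-\vt(\gamma(s))\big|_{\gamma(s)}\,ds.
\end{equation}
\end{theorem}

\begin{proof}
By Proposition \ref{prop_mono}, $|\vt|$ and $|\chi|$ are non-increasing along a solution, so $|V|$ is bounded. Since $g_\alpha\leq C(1+|\alpha|_0)g_0$, we get $|\dot\alpha|_0\leq C(1+|\alpha|_0)^{1/2}$. Thus $\alpha(t)$ is bounded on bounded intervals. By \eqref{eqn_trace},
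\[
 \ddt\log(\omega^n/\omega_0^n)=\tr_\omega\dot\omega=\vt(V)
\]
is bounded as well. Hence on bounded intervals $\alpha(t)$ stays in a compact subset of $\Omega$, and it exists for all $t\geq0$.

Proposition \ref{prop_mono} (i) says that $d\Phi_t$ does not increase lengths. The curve $s\mapsto\Phi_{s_1-s}(\gamma(s))$ has velocity $d\Phi_{s_1-s}(\gamma'-\vt(\gamma))$, and \eqref{eqn_defect} follows.
\end{proof}

\section{Curvature bounds and steady limits}\label{sec_curv}

From now on $g(t)=g_{\alpha(t)}$ is the solution with $\alpha(0)=0$. After pulling back by the flow of a multiple of the Lee vector field, which is left-invariant and thus complete, the pair $(g,c)$ solves the generalized Ricci flow \cite{ST13}:
\begin{equation}\label{eqn_grf}
 \partial_tg=-\Ric+\tfrac14c^2,\qquad \partial_tc=-\unm dd^*c,\qquad c^2(X,Y):=\la\iota_Xc,\iota_Yc\ra.
\end{equation}
The Ricci tensor of $\nabla^+$ is $\Ric^+=\Ric-\frac14c^2-\frac12d^*c$. For homogeneous solutions of \eqref{eqn_grf} one has \cite{Str23,FLS24}
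\begin{equation}\label{eqn_S}
 \dot S=|\Ric^+|^2,\qquad \tr\Ric^+=S-\tfrac16|c|^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_A}]
Existence is part of Theorem \ref{thm_contr}. The Lee form $\theta$ is, up to sign, $X\mapsto\tr_\omega(\iota_{JX}c)$. It is bounded, by \eqref{eqn_V} and Proposition \ref{prop_mono}, and so is $d^*\theta=U(\theta^\sharp)$. Every SKT metric satisfies $\frac16|c|^2=|\theta|^2+d^*\theta$ by \cite[(2.13)]{AI01}. Hence $m:=\sup_t\frac16|c|^2$ is finite.

If $S>m$ at some time, then from that time on \eqref{eqn_S} gives $\dot S\geq(S-m)^2/2n$. So $S$ blows up in finite time, which is impossible. Therefore $S(0)\leq S\leq m$, and Lemma \ref{lem_app} bounds each $|T_k|$ on $[1,\infty)$.
\end{proof}

As long as $S\leq0$, \eqref{eqn_S} gives $\dot S\geq S^2/2n$. Thus $S\geq-2n/t$ for all $t>0$, and $0\leq S_\infty<\infty$.

\begin{lemma}\label{lem_III}
If $S_\infty=0$, then for all $t>0$ we have $|T_k|\leq C_kt^{-(k+1)/2}$ and
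\[
 |V|^2+|\dot g|+|\chi(V)|\leq Ct^{-1},\qquad |\dot c|\leq Ct^{-3/2}.
\]
\end{lemma}

\begin{proof}
We have $-2n/t\leq S\leq0$, so Lemma \ref{lem_app} on $[t/2,t]$ bounds the $T_k$. The bounds on $\dot\omega=-(\rho^B)^{1,1}$ and $\dot c=d\dot\omega(J\cdot,J\cdot,J\cdot)$ follow. The trace of $\nabla^+U$ is $\operatorname{div}U^\sharp=-|U|^2$, so Proposition \ref{prop_mono} gives $\ddt|U|^2\leq-|U|^4/2n$. Hence $|U|^2\leq2n/t$, and \eqref{eqn_V} bounds $|V|$. Finally, $\chi(V)=|V|^2-\tr_\omega\dot\omega$.
\end{proof}

No decay of $|\chi|$, $|\vt|$ or the norm of the Lie bracket is claimed, and none will be needed.

\begin{proof}[Proof of Theorem \ref{thm_B} (ii)]
Let $Y=\vt^\sharp$ and $Z=\chi^\sharp$, so that $V=Y+Z$, and write $\dot g=g(h\cdot,\cdot)$. By Proposition \ref{prop_mono}, $|Y|$ and $|Z|$ are bounded and $\varepsilon:=|\nabla^-Y|+|\nabla^+Z|$ lies in $L^2(0,\infty)$. Since $\nabla^\pm$ has torsion $\pm c$,
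\[
 d\vt=-\iota_Yc+O(\varepsilon),\qquad d\chi=\iota_Zc+O(\varepsilon).
\]
In particular $g(hY,\cdot)=\unm c(Y,JY,\cdot)+O(\varepsilon)$. Apply \eqref{eqn_bochner} to $Y$, using $\rho^B(Y,JY)=-g(hY,Y)$:
\begin{align*}
 |h|^2-|\nabla^-Y|^2&=g(hY,Y+2Z)=c(Y,JY,Z)+O(\varepsilon)\\
 &=-\chi([Y,JY])+O(\varepsilon).
\end{align*}
Now $[Y,JY]=\nabla^+_YJY-\nabla^-_{JY}Y=J\nabla^-_YY-\nabla^-_{JY}Y=O(\varepsilon)$. Hence $|h|^2\leq\varepsilon^2+C\varepsilon$, and $\int_t^{t+1}|h|^2\to0$. Also $\int_t^{t+1}|\Ric^+|^2\to0$ by \eqref{eqn_S}. The bounds on the $T_k$ make both integrands Lipschitz in $t$, so both tend to zero.

By (F1) and (F2), subsequential local limits exist and are locally homogeneous. They satisfy $(\rho^B)^{1,1}=0$ and $\Ric^+=0$. They are not flat, since their scalar curvature is at least $S_\infty>0$.
\end{proof}

\section{Expanding limits}\label{sec_exp}

Throughout this section we assume that $S_\infty=0$.

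\subsection{Comparing metrics}

The largest eigenvalue of a positive form is at most its trace. Hence \eqref{eqn_trace} gives, for all $\alpha,\beta\in\Omega$,
\begin{equation}\label{eqn_compare}
 g_\beta\leq(\tr_{\omega_\alpha}\omega_\beta)\,g_\alpha,\qquad \tr_{\omega_\alpha}\omega_\beta=n+(\beta-\alpha)(V_\alpha).
\end{equation}
The Lie bracket enters this inequality only through $V_\alpha$. Recall also that $g'\leq\lambda g$ implies $|a|_g\leq\lambda^{1/2}|a|_{g'}$ for $1$-forms $a$.

\begin{lemma}\label{lem_close}
Let $\alpha,\beta\in\Omega$, and suppose that $\eta:=\dist(\alpha,\beta)\max\{|V_\alpha|_\alpha,|V_\beta|_\beta\}\leq1$. Then $e^{-C\sqrt\eta}g_\alpha\leq g_\beta\leq e^{C\sqrt\eta}g_\alpha$, with $C=C(n)$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a curve from $\alpha$ to $\beta$, and set $v=|V_\alpha|_\alpha$ and $r(s)=|\gamma(s)-\alpha|_\alpha$. By \eqref{eqn_compare}, $g_\gamma\leq(n+vr)g_\alpha$. Thus $r'\leq|\gamma'|_\alpha\leq(n+vr)^{1/2}|\gamma'|_\gamma$. Integrating and minimizing over $\gamma$ yields $\tr_{\omega_\alpha}\omega_\beta\leq(\sqrt n+\eta/2)^2$. The same holds with $\alpha$ and $\beta$ exchanged. So the eigenvalues $\lambda_1,\dots,\lambda_n$ of $\omega_\beta$ relative to $\omega_\alpha$ satisfy
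\[
 \sum_i(\log\lambda_i)^2\leq\sum_i(\lambda_i+\lambda_i^{-1}-2)\leq2\sqrt n\,\eta+\unm\eta^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem_potential}
For $0\leq s\leq t$ we have $g(s)\leq Cg(t)$. Moreover, $|\alpha(t)+t\chi|_{\alpha(t)}\leq C\sqrt t$.
\end{lemma}

\begin{proof}
Fix $t>0$ and set
\[
 b(s):=\alpha(t)-\alpha(s)+(t-s)\chi=\int_s^tV^\flat(\sigma)\,d\sigma,\qquad y(s):=1+t^{-1/2}|b(s)|_{\alpha(t)}.
\]
By \eqref{eqn_compare} and Lemma \ref{lem_III},
\[
 \tr_{\omega(t)}\omega(s)=n-b(s)(V(t))+(t-s)\chi(V(t))\leq Cy(s).
\]
Hence $g(s)\leq Cy(s)g(t)$, and
\[
 |y'(s)|\leq t^{-1/2}|V^\flat(s)|_{\alpha(t)}\leq Cy(s)^{1/2}(st)^{-1/2}.
\]
Since $y(t)=1$ and $\int_0^t(st)^{-1/2}ds=2$, the function $y$ is bounded on $[0,t]$ by a constant independent of $t$. Both claims follow.
\end{proof}

\subsection{Semialgebraic approximation}

We need three facts about semialgebraic sets \cite{BCR98,vdD98}. Sets defined from them by quantifiers over real variables are semialgebraic. A semialgebraic family of non-empty sets has a semialgebraic section. A semialgebraic function on $(0,\infty)$ is either eventually zero or asymptotic to $Ct^p$, with $C\neq0$ and $p\in\mathbb Q$.

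\begin{proposition}\label{prop_semialg}
For every $\epsilon>0$ and $m\in\mathbb N$ there is a semialgebraic map $\beta:(0,\infty)\to\Omega$ such that, for all $t>0$,
\[
 e^{-\epsilon}g(t)\leq g_{\beta(t)}\leq e^{\epsilon}g(t),\qquad |T_k(g_{\beta(t)})|\leq C_kt^{-(k+1)/2}\quad(k\leq m).
\]
Here the $C_k$ are the constants of Lemma \ref{lem_III}.
\end{proposition}

\begin{proof}
Let $C_*$ be a constant with $|V(t)|\leq C_*t^{-1/2}$ and $|\alpha(t)+t\chi|_{\alpha(t)}\leq C_*t^{1/2}$ for all $t>0$. Fix $\delta\in(0,1)$ and $L\in\mathbb N$. Given $t>0$, let $\delta^2t=t_0<\dots<t_L=t$ be equally spaced. Let $\mathcal P_t$ be the set of all $(\beta_0,\dots,\beta_L)\in\Omega^{L+1}$ with the following properties, where $\gamma$ is the piecewise affine curve with $\gamma(t_j)=\beta_j$:
\begin{enumerate}[(a)]
\item $|\beta_0+t_0\chi|_{\beta_0}\leq C_*\sqrt{t_0}$;
\item $|\gamma'(s)-\vt(\gamma(s))|_{\gamma(s)}\leq\delta t^{-1/2}$ for all $s\in[t_0,t]\setminus\{t_0,\dots,t_L\}$;
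\item $|V_{\beta_L}|_{\beta_L}\leq C_*t^{-1/2}$, and $|T_k(g_{\beta_L})|\leq C_kt^{-(k+1)/2}$ for $k\leq m$.
\end{enumerate}
The form $\vt$ and the squared norms above are rational functions of the potential. So the $\mathcal P_t$ form a semialgebraic family.

\medskip
\noindent\textbf{The sets $\mathcal P_t$ are non-empty.}
We claim that if $L$ is large in terms of $\delta$, then $(\alpha(t_j))_j\in\mathcal P_t$ for every $t$. Properties (a) and (c) hold by the choice of the constants. On $[t_0,t]$, Lemma \ref{lem_III} gives
\[
 |\dot g|\leq C_\delta t^{-1},\qquad |c|\leq C_\delta t^{-1/2},\qquad |\dot c|\leq C_\delta t^{-3/2}.
\]
Let $s,s'\in[t_j,t_{j+1}]$. The tensors $g_{\gamma(s)}$ and $c_{\gamma(s)}$ are convex combinations of the values of $g$ and $c$ at $t_j$ and $t_{j+1}$. Hence they differ from $g(s')$ and $c(s')$ by at most $C_\delta/L$ and $C_\delta t^{-1/2}/L$ respectively, measured in any of these metrics. By \eqref{eqn_V}, $\vt(X)-\tr_\omega(\iota_Xc)$ does not depend on the metric. Therefore
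\[
 |\vt(\alpha(s'))-\vt(\gamma(s))|_{\gamma(s)}\leq C_\delta t^{-1/2}/L.
\]
On $(t_j,t_{j+1})$ the velocity $\gamma'$ is the average of $\vt(\alpha(s'))$ over $s'$. So (b) holds for $L\geq C_\delta/\delta$.

\medskip
\noindent\textbf{Every element of $\mathcal P_t$ ends near $\alpha(t)$.}
Write $\beta_0-\alpha(t_0)=(\beta_0+t_0\chi)-(\alpha(t_0)+t_0\chi)$. On the segment from $\alpha(t_0)$ to $\beta_0$ the metric is $\sigma g_{\beta_0}+(1-\sigma)g(t_0)$, which dominates each of its two summands. By (a),
\[
 \dist(\beta_0,\alpha(t_0))\leq C_*\sqrt{t_0}\int_0^1\big(\sigma^{-1/2}+(1-\sigma)^{-1/2}\big)d\sigma=4C_*\delta\sqrt t.
\]
Theorem \ref{thm_contr} and (b) then give $\dist(\beta_L,\alpha(t))\leq(4C_*+1)\delta\sqrt t$. By (c), Lemma \ref{lem_close} applies with $\eta\leq C_*(4C_*+1)\delta$ when $\delta$ is small. Thus $e^{-\epsilon}g(t)\leq g_{\beta_L}\leq e^\epsilon g(t)$, once $\delta$ is small in terms of $\epsilon$.

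\medskip
We conclude by letting $\beta(t)$ be the last component of a semialgebraic section of the family $\mathcal P_t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_D}]
For each $\epsilon$, the function $g(t)(X,X)$ is within a factor $e^\epsilon$ of a positive semialgebraic function, and the latter is asymptotic to some $C_\epsilon t^p$. The rational exponent $p$ cannot depend on $\epsilon$. Letting $\epsilon\to0$ shows that $t^{-p}g(t)(X,X)$ has a finite positive limit. Lemma \ref{lem_potential} gives $g(0)\leq Cg(t)$, so $p\geq0$. It also gives $|\alpha+t\chi|_0\leq C\sqrt t\,(1+|\alpha|_0)^{1/2}$, so $|\alpha(t)|_0\leq C(1+t)$ and $p\leq1$. The last assertion follows by polarization.
\end{proof}

\subsection{Convergence to a soliton}

\begin{lemma}\label{lem_cont}
Let $g_j,g'_j$ be left-invariant Hermitian metrics on $(\G,J)$ with $g_j'=(1+o(1))g_j$. Suppose that each $|T_k|$ is bounded along both sequences. Then $P(g_j)-P(g_j')\to0$ for every scalar invariant $P$.
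\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. By (F1) we may assume that both sequences converge locally, on a ball $B_r$ on which all exponential maps are local diffeomorphisms. Curves from $e$ of $g_j'$-length less than $r$ lift through the exponential map of $g_j'$. Lifting the radial geodesics of $g_j$ gives, for large $j$, maps $\psi_j:B_{r/2}\to B_r$ which fix $0$ and cover the identity of $\G$. They are holomorphic for the pulled-back complex structures, and $\psi_j^*g_j'=(1+o(1))g_j$. Exchanging the roles of the two metrics gives their inverses on a fixed neighborhood of $0$.

By the Arzel\`a-Ascoli theorem, a subsequence of the $\psi_j$ converges to a map $\psi$ between the two limits which preserves distances near $0$. So $\psi$ is a smooth local isometry. The differentials $d\psi_j$ converge weakly, and the complex structures uniformly, so $\psi$ is holomorphic. Hence the two limits have the same scalar invariants.
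\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_B} (i) and of the last assertion of Theorem \ref{thm_B}]
Let $P$ be a scalar invariant, and let $\beta_j$ be the map given by Proposition \ref{prop_semialg} for $\epsilon=1/j$ and $m=j$. For large $j$, the function $f_j(t):=P(t^{-1}g_{\beta_j(t)})$ is bounded and semialgebraic, so it has a limit as $t\to\infty$. Lemma \ref{lem_cont}, applied along arbitrary sequences of times, shows that $f_j(t)\to P(t^{-1}g(t))$ uniformly in $t$ as $j\to\infty$. Consequently
\begin{equation}\label{eqn_limit}
 \lim_{t\to\infty}P(t^{-1}g(t))\quad\text{exists for every scalar invariant }P.
\end{equation}
By Lemma \ref{lem_III} and (F1), every sequence of times tending to infinity has a subsequence along which $t^{-1}g(t)$ converges locally, on a ball of fixed radius. By \eqref{eqn_limit} and (F2), all these limits are locally homogeneous and agree up to a unitary change of normal coordinates. So the whole family converges to a single $(\bar J,\bar g)$.

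To see that $\bar g$ is a soliton, take $t_j\to\infty$ and pull back the solutions $s\mapsto t_j^{-1}g(st_j)$ by the charts used for $s=1$. By Lemma \ref{lem_III} and \cite[Lemma 2.4]{Ham95}, a subsequence converges smoothly to a pluriclosed flow solution $\bar g(s)$, $s>0$, on $(B_r,\bar J)$, with $\bar g(1)=\bar g$. By \eqref{eqn_limit}, the scalar invariants of $s^{-1}\bar g(s)$ are those of $\bar g$. Thus (F2) provides germs of biholomorphisms $\varphi_s$ fixing $0$ with $\bar g(s)=s\,\varphi_s^*\bar g$.

These germs can be chosen to depend smoothly on $s$. Indeed, take $m$ so large that $(T_0,\dots,T_m)$ has the same stabilizer in $\U(n)$ as the full sequence $(T_k)_k$ of $\bar g$. In a smooth family of unitary frames at $0$, the tensors $(T_0,\dots,T_m)$ of $s^{-1}\bar g(s)$ describe a smooth curve in a single $\U(n)$-orbit. A smooth lift of this curve to $\U(n)$, equal to the identity at $s=1$, gives the required $\varphi_s$.

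If $g'(t)=g_{\alpha'(t)}$ is another solution with $S_\infty=0$, then $\dist(\alpha(t),\alpha'(t))$ is bounded by Theorem \ref{thm_contr}. Lemmas \ref{lem_III} and \ref{lem_close} give $g'(t)=(1+O(t^{-1/4}))g(t)$. By Lemma \ref{lem_cont} and (F2), the two limits agree.

Finally, if $\ggo$ does not contain $\sug(2)$, then the universal cover of $\G$ is diffeomorphic to Euclidean space. By \cite{BB78}, every left-invariant metric then has $\scal\leq0$. So $S\leq0$ and $S_\infty=0$ for every solution.
\end{proof}

\section{Solvmanifolds}\label{sec_solv}

In this section $\G$ is simply-connected and solvable, so that Theorem \ref{thm_B} (i) applies to every solution. To make the convergence global we need coordinates which are controlled by the curvature alone.

\begin{lemma}\label{lem_coord}
Let $g$ be a left-invariant metric on $\G$ with $\scal\geq-\Lambda$. There is a diffeomorphism $\Psi:\RR^{2n}\to\G$ with $\Psi(0)=e$ such that, for each $r>0$ and some $C=C(n,\Lambda,r)$:
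\begin{enumerate}[(i)]
\item $C^{-1}g_{\mathrm{Eucl}}\leq\Psi^*g\leq Cg_{\mathrm{Eucl}}$ on $B_r$;
\item $\Psi(B_C)$ contains the $g$-ball of radius $r$ around $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ngo=[\ggo,\ggo]$, a nilpotent ideal, and let $\{W_i\}$ be an orthonormal basis of $\ag=\ngo^\perp$. Denote the bracket by $\mu$. The Killing form vanishes on $\ngo$, so the scalar curvature formula \cite[7.39]{Bes87} becomes
\[
 -\scal=|U|^2+\tfrac14\big|\mu|_{\ngo\times\ngo}\big|^2+\tfrac14\big|\mu|_{\ag\times\ag}\big|^2+\sum_i\big|\operatorname{sym}(\ad W_i|_\ngo)\big|^2.
\]
Hence the bracket of $\ngo$ is bounded in terms of $\Lambda$. So is the symmetric part of $\ad W_i$ on $\ggo$, and it follows that $\|e^{\ad W}\|\leq e^{C|W|}$ for $W\in\ag$.

Identify $(\ggo,g)$ with $\RR^{2n}$ and define $\Psi(X+W)=\exp X\exp W$, for $X\in\ngo$ and $W\in\ag$. This is a diffeomorphism, because $\exp\ngo$ is a simply-connected nilpotent group and $\G/\exp\ngo$ is a vector group. With $q(z)=(1-e^{-z})/z$, its left-trivialized differential is
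\[
 X'+W'\longmapsto e^{-\ad W}q(\ad X)X'+\int_0^1e^{-s\ad W}W'\,ds.
\]
The first term lies in $\ngo$, and the second equals $W'$ modulo $\ngo$. On $\ngo$, the maps $q(\ad X)^{\pm1}$ are universal polynomials in $\ad X|_\ngo$. This proves (i).

Along a unit speed curve of length at most $r$ starting at $e$, we have $|W'|\leq1$ and $X'=q(\ad X)^{-1}w$, with $w\in\ngo$ and $|w|\leq C$. Let $\ngo=\ngo^1\supset\ngo^2\supset\cdots$ be the lower central series. Modulo $\ngo^{k+1}$, the right-hand side depends only on $w$ and on $X$ modulo $\ngo^k$. Induction on $k$ bounds $|X|$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_C}]
By Lemma \ref{lem_III}, Lemma \ref{lem_coord} applies to the metrics $t^{-1}g(t)$ with a fixed $\Lambda$, giving maps $\Psi_t$. The volumes of unit balls are thus bounded below, and so is the injectivity radius \cite{CGT82}. By \cite{Ham95}, every sequence $t_j\to\infty$ has a subsequence along which the flows $t_j^{-1}g(st_j)$, together with $J$, converge in the pointed Cheeger-Gromov sense to a complete solution $(M,\bar J,\bar g(s))$. By Lemma \ref{lem_coord}, the maps $\Psi_{t_j}$ subconverge to a homeomorphism $\RR^{2n}\to M$. So $M$ is simply-connected.

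Local holomorphic isometries between complete, simply-connected, real analytic Hermitian manifolds extend globally. Hence Theorem \ref{thm_B} (i) shows that $(M,\bar J,\bar g(1))$ is homogeneous and depends only on $[\omega_0]$, and not on the sequence. For the same reason the germs $\varphi_s$ extend to biholomorphisms of $M$.

The left translations of $\G$ subconverge to a closed transitive group of holomorphic isometries of $M$ \cite[\S3]{FY92}. This group is solvable, since a bound on the derived length passes to the limit. Let $\hg$ be its Lie algebra and $\kg$ the isotropy subalgebra. An element of $\kg\cap[\hg,\hg]$ acts on the tangent space by a map which is both nilpotent and skew-symmetric, so it is zero. Choose a complement $\bar\ggo$ of $\kg$ containing $[\hg,\hg]$. It is an ideal, and the corresponding connected group $\bar\G$ acts transitively on $M$ with discrete isotropy. As $M$ is simply-connected, the action is simply transitive.

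A flat K\"ahler metric in $[\omega_0]$ is a constant solution with $S=0$, so $g(t)$ converges to it by Theorem \ref{thm_B} (i). Conversely, suppose that $(\rho^B)^{1,1}(\bar g)=0$. Then $t|\dot g|\to0$, so all the exponents in Corollary \ref{cor_D} vanish. Thus $g(t)$ converges to a metric in $[\omega_0]$, which is flat and K\"ahler by Lemma \ref{lem_III}.
\end{proof}

\begin{example}\label{ex_class}
Let $\ggo$ have complex basis $e_1,e_2,z_1,z_2$, with non-zero brackets $[e_i,Je_i]=z_i$. For $x>0$ and $0\leq\sigma<1$, consider the Hermitian metric for which $\CC e_1$, $\CC e_2$ and the center are mutually orthogonal, and
\[
 |e_i|^2=x,\qquad |z_i|=1,\qquad g(z_1,z_2)=0,\qquad \omega(z_1,z_2)=\sigma.
\]
It is SKT. By Lemma \ref{lem_rho}, the flow is given by $\dot x=1/x$ with $\sigma$ constant. Using the dilations $(e_i,z_i)\mapsto(\lambda e_i,\lambda^2z_i)$, one sees that these solutions are self-similar. The real span of $z_1,z_2$ is the positive eigenspace of $\Ric$, so $\sigma$ is invariant under scaling and holomorphic isometries. Hence different invariant Aeppli classes on the same $(\G,J)$ can have different limits.
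\end{example}

\appendix

\section{Derivative estimates}\label{app}

We use the gap theorem of B\"ohm, Lafuente and Simon \cite{BLS19}: every homogeneous Riemannian manifold satisfies $|\Rm|\leq C|\Ric|$, with $C$ depending only on the dimension. The argument below adapts their curvature estimate for the Ricci flow.

\begin{lemma}\label{lem_app}
If a left-invariant pluriclosed flow solution satisfies $|S|\leq\Lambda/\tau$ on $[t-\tau,t]$, then $|T_k|\leq C(n,k,\Lambda)\,\tau^{-(k+1)/2}$ at time $t$, for all $k\geq0$.
\end{lemma}

\begin{proof}
After scaling we may work on $[0,1]$. The norms in question are invariant under diffeomorphisms, so we may use \eqref{eqn_grf}. By \eqref{eqn_S}, $\int_0^1|\Ric^+|^2\leq2\Lambda$. The formula for the trace then bounds $\int_0^1|c|^4$, and therefore also $\int_0^1|\Ric|^2$. By the gap theorem, $\int_0^1|\Rm|^2\leq C$.

Under \eqref{eqn_grf}, $(\partial_t-\unm\Delta)T_k$ is a sum of contractions $T_{i_1}*\cdots*T_{i_r}$ with $r\geq2$ and $\sum_j(i_j+1)=k+3$, see \cite[Ch.~5]{GFS21}. All norms are constant in space. Hence
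\begin{align}
 \ddt|c|^2&\leq-\unm|\nabla c|^2+C(|\Rm|^2+|c|^4),\label{eqn_c}\\
 \ddt|T_k|^2&\leq-|T_{k+1}|^2+C|T_k|\sum|T_{i_1}|\cdots|T_{i_r}|,\qquad k\geq1.\label{eqn_Tk}
\end{align}
Integrate \eqref{eqn_c} from a time in $[0,\frac14]$ at which $|c|\leq C$. This shows that $Q:=|T_1|^2+|c|^4$ satisfies $\int_{1/4}^1Q\leq C$.

After absorbing the term $|T_1||T_2||c|$, the inequalities \eqref{eqn_c} and \eqref{eqn_Tk} give $\dot Q\leq C'Q^{3/2}$. So for $s\in[\frac12,1]$ we have $Q\geq Q(s)/4$ on the interval of length $\min\{\frac14,(C')^{-1}Q(s)^{-1/2}\}$ ending at $s$. Together with the integral bound, this gives $Q\leq C$ on $[\frac12,1]$.

Finally, suppose that $T_0,\dots,T_k$ are bounded on $[s_k,1]$, with $k\geq1$ and $s_k<1$. There \eqref{eqn_Tk} gives
\[
 \ddt|T_k|^2\leq-\unm|T_{k+1}|^2+C,\qquad \ddt|T_{k+1}|^2\leq C(1+|T_{k+1}|^2).
\]
For a large constant $D$, the derivative of $(t-s_k)|T_{k+1}|^2+D|T_k|^2$ is therefore bounded above. This bounds $T_{k+1}$ on $[\frac{1+s_k}2,1]$, and the lemma follows by induction.
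\end{proof}

\end{document}
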